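\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notationconv}[theorem]{Notation/Convention}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\aff}{\mathbb A}
\newcommand{\cF}{\mathscr F}
\newcommand{\cO}{\mathscr O}
\newcommand{\cI}{\mathscr I}
\newcommand{\cW}{\mathscr W}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gp}{\mathfrak p}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\wt}{\widetilde}
\newcommand{\gquot}{/\!\!/}
\DeclareMathOperator{\Proj}{Proj}
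\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Quartic $K3$ surfaces over the integers]{GIT versus Baily--Borel compactification for quartic $K3$ surfaces over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Laza and O'Grady predicted a decomposition of the period map of complex quartic surfaces into elementary birational modifications. Ascher, DeVleming and Liu proved the prediction by means of K-stability. We show that the decomposition exists over $\ZZ$ and in every characteristic, with the same critical values and with centers flat over $\ZZ$. On the GIT side, all the centers of the flips come from coordinate subspaces of one explicit family of surfaces. The two-parameter refinement of Ascher--DeVleming--Liu extends over $\ZZ[1/2]$, and we show that it fails at the prime $2$.
\end{abstract}
\maketitle

\section{Introduction}

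The moduli space of $K3$ surfaces of degree $4$ has two natural compactifications: the GIT quotient of the space of quartics, analyzed by Shah \cite{Sh}, and the Baily--Borel compactification of the period space. Refining work of Looijenga \cite{Lo}, Laza and O'Grady \cite{LO19,LO18} predicted how to pass from one to the other by elementary birational modifications. Both compactifications are defined over $\ZZ$. The purpose of this paper is to prove that the modifications are too.

Let us recall the picture over $\CC$. Let $\cF\subset\cF^*$ be the period space and its Baily--Borel compactification, $\gM$ the GIT quotient, and $\gp\colon\gM\dashrightarrow\cF^*$ the period map. Let $\lambda$ be the Hodge class, $H_h$ and $H_u$ the hyperelliptic and unigonal divisors, and $\Delta=(H_h+H_u)/2$. The models
\[
\cF(\beta)=\Proj R(\cF,\lambda+\beta\Delta),\qquad \beta\in[0,1]\cap\QQ,
\]
interpolate between $\cF^*$ and $\gM$. The predicted critical values are
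\begin{equation}\label{crit}
0,\ \tfrac19,\ \tfrac17,\ \tfrac16,\ \tfrac15,\ \tfrac14,\ \tfrac13,\ \tfrac12,\ 1 .
\end{equation}
At $\beta=1/k$, $k\ge2$, a Shimura subvariety $Z^j\subset\cF$ of codimension $j$ is flipped to a stratum of Shah's Type IV locus. Here $j=k+1$ for $k=6,7$, and $j=k$ otherwise. At $\beta=1$ the divisors $H_h$ and $H_u$ are contracted to the double quadric $\omega$ and to the tangent developable $\upsilon$ of the twisted cubic.

In \cite{LO18} this is verified at $\beta=1$ and, in essence, at $\beta=1/2$. The analogous statement for $H_h$ is proved in \cite{LO21}. The whole prediction was proved by Ascher, DeVleming and Liu \cite[Theorem 1.2]{ADL}. They showed more: the rings
\[
R(a,b)=R\bigl(\cF,\lambda+\tfrac a2H_h+\tfrac b2H_u\bigr),\qquad a,b\in\QQ_{>0},
\]
are finitely generated, and the walls are $b=1$ and the lines on which $a$ takes one of the positive values \eqref{crit}. Their proof uses K-moduli spaces of threefold pairs, and it is confined to characteristic zero.

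From now on $\gM$ and $\cF\subset\cF^*$ denote the models over $\ZZ$ (see Subsection \ref{ss:period}), and $H_h,H_u$ denote flat closures.

\begin{theorem}\label{main}
Let $\beta\in[0,1]\cap\QQ$.
\begin{enumerate}
\item The $\ZZ$-algebra $R(\cF,\lambda+\beta\Delta)$ is finitely generated. One has $\cF(0)=\cF^*$ and $\cF(1)=\gM$, and the critical values of $\beta$ are exactly those in \eqref{crit}.
\item The map $\cF(\epsilon)\to\cF^*$ is a small morphism. The map $\cF(1-\epsilon)\to\gM$ is a morphism with exceptional locus $H_h\cup H_u$. It contracts these divisors to two sections $\omega,\upsilon$ of $\gM$ over $\ZZ$, which meet exactly in characteristic $2$.
\item For $k\in\{2,3,4,5,6,7,9\}$ the diagram
\[
\cF(\tfrac1k-\epsilon)\longrightarrow\cF(\tfrac1k)\longleftarrow\cF(\tfrac1k+\epsilon)
\]
is a flip, and both exceptional loci are flat over $\ZZ$. On the left the exceptional locus is the closure of the strict transform of $Z^j$. On the right it consists of the semistable surfaces
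\begin{equation}\label{family}
\begin{aligned}
x_0x_2+x_1^2+t_1x_1x_3&=t_0y,\\
y^2+(t_2x_3^2+t_4x_2x_3+t_6x_2^2)\,y&=x_0x_3^3+x_1(t_3x_3^3+t_5x_2x_3^2+t_7x_2^2x_3+t_9x_2^3)+t_5'x_2^3x_3
\end{aligned}
\end{equation}
in $\PP(1,1,1,1,2)$ whose parameters of index greater than $k$ vanish.
\item Let $\Bbbk$ be an algebraically closed field of any characteristic, and let $\nu$ denote normalization. Then $R(\cF_\Bbbk^\nu,\lambda+\beta\Delta)$ is finitely generated, and its $\Proj$ is $\cF(\beta)_\Bbbk^\nu$. In particular the critical values over $\Bbbk$ are those in \eqref{crit}.
\end{enumerate}
\end{theorem}

The exceptional loci on the right have relative dimensions $1,2,3,5,6,7,8$. The one for $k=5$ is contracted to a curve, which is why its dimension is one more than the label $W_4$ of \cite{LO18} suggests.

For the two-parameter family, the prime $2$ is a true exception.

\begin{theorem}\label{two}
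Let $a,b\in(0,1]\cap\QQ$. Over $\ZZ[1/2]$ the rings $R(a,b)$ are finitely generated, with the same walls as over $\CC$. The same is true over $\ZZ$ in the region $a<b$. Over $\ZZ_{(2)}$, the rectangle $(\frac12,1)\times(0,1)$, which is a chamber over $\CC$, is not contained in a chamber.
\end{theorem}

We do not determine the walls at the prime $2$ in the region $b<a$, nor do we prove finite generation there.

In Section \ref{s:param} we construct a parameter space over $\ZZ$ for quartics and double covers of quadrics. Section \ref{s:base} determines the base locus of integral modular forms on it. Over $\CC$ one does this with mixed Hodge theory; we use the height of the formal Brauer group. Section \ref{s:strata} studies the family \eqref{family}. In Section \ref{s:flips} we cross the walls one at a time, starting from $\gM$. The contractions come from theorems of Keel and Witaszek, and the flips from a substitute for Luna's slice theorem. In Section \ref{s:ups} we extract the unigonal divisor and prove the two theorems.

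We use \cite{ADL} for semiampleness on the generic fiber and to recognize the loci $Z^j$, so we do not give a new proof over $\CC$. Several ideas come from the complex case. The surfaces fixed at the walls are integral forms of double covers branched along the critical curves of \cite{LO21}. Degenerating quartics to them inside $\PP(1,1,1,1,2)$ is the method of \cite{ADL}. Our normal forms are characteristic-free versions of those of Shah \cite{Sh}; see also Urabe \cite{Ur}.

\begin{notationconv}
We let $G=\SL_4$, with diagonal torus $T$, and $S^d$ is the module of forms of degree $d$ in $x_0,\dots,x_3$. Rings of sections are taken in sufficiently divisible degrees. The letter $\Bbbk$ denotes an algebraically closed field, and $\epsilon$ a small positive rational number. An open subset is \emph{big} if its complement has codimension at least $2$. A $K3$ surface may have rational double points.

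Let $K$ be an algebraic closure of $\Bbbk((\tau))$. A $K$-point is \emph{near} a $\Bbbk$-point $z$ if it extends to the valuation ring with reduction $z$. A one-parameter subgroup (1-PS) $\rho$ \emph{contracts} $x$ to $z$ if $\rho(\tau)x$ is near $z$.
\end{notationconv}

\section{The period space and a parameter space over $\ZZ$}\label{s:param}

\subsection{The period space}\label{ss:period}
The lattice $U^2\oplus E_8^2\oplus\langle-4\rangle$ is maximal. Its GSpin Shimura variety therefore has a normal flat model over $\ZZ$, obtained by normalizing the smooth model attached to a larger self-dual lattice \cite[\S4.4]{AGHM}. Over $\CC$ its coarse space is a double cover of the period space. We let $\cF$ be the quotient of the coarse space by the covering involution, and $\cF^*$ the corresponding quotient of the minimal compactification. We use the following facts.

\smallskip
(F1) \emph{The scheme $\cF^*$ is normal, projective and flat over $\ZZ$, and $\lambda$ is ample on it. Its geometric fibers are irreducible, and they meet the boundary in dimension at most $1$.} See \cite[Theorems 1 and 3]{MP19}. For irreducibility, the fibers of the GSpin model are geometrically normal \cite[\S7]{HM}. Hence so are those of a suitable toroidal compactification, and these are connected by Zariski's theorem.

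\smallskip
(F2) \emph{The moduli stack of quasi-polarized smooth $K3$ surfaces of degree $4$ is smooth over $\ZZ$ outside finitely many superspecial points. On the smooth locus the period map extends to a quasi-finite morphism to $\cF$, compatibly with $F$-crystals.} See \cite{MP15}, \cite[Appendix]{KM} and \cite[\S\S5--6]{IIK}.

\smallskip
(F3) \emph{There are sections $\theta_1$ on $\cF_{\FF_p}$, and $\theta_2$ on $\{\theta_1=0\}$, of positive multiples of $\lambda$, with the following property. For $n=1,2$, a $K3$ surface of height at least $n$ has height greater than $n$ if and only if $\theta_n$ vanishes at its period point.} These are powers of the first two Hasse invariants \cite{Og}. Indeed, the de Rham bundle $\mathbf L$ of the self-dual lattice has a Hodge filtration $F^2\subset F^1$ and a conjugate filtration $C_0\subset C_1$, with
\[
\mathbf L/F^1=\lambda^{-1},\qquad C_0=(\mathbf L/F^1)^{(p)},\qquad C_1/C_0=(F^1/F^2)^{(p)}.
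\]
The first invariant is $C_0\to\mathbf L/F^1$. Where it vanishes, the second is $C_0^{(p)}\to C_1/C_0\to\mathbf L/F^1$.

\smallskip
(F4) \emph{Over $\QQ$, the varieties $\gM$ and $\cF\setminus(H_h\cup H_u)$ are isomorphic in codimension one. The divisor $H_h$ is the exceptional divisor of Kirwan's blow-up of $\omega$, and $H_u$ lies over $\upsilon$. The hyperplane class $L$ corresponds to $\lambda+\Delta$.} See \cite[\S4]{LO19} and \cite[\S5]{LO18}.

\subsection{General tools}
We use GIT over $\ZZ$ as in \cite{Se}, together with the following results.

\emph{Kempf's theorem} \cite{Kem}. Let $G$ act on an affine $\Bbbk$-scheme of finite type. If a closed invariant subset meets the closure of the orbit of $x$, then some 1-PS takes $x$ into that subset in the limit. The 1-PS can be chosen to commute with any given torus fixing $x$.

\emph{Keel's theorem} \cite[Theorem 1.9]{Kee}. A nef line bundle on a projective scheme over a field of positive characteristic is semiample if it is semiample on the union of the subvarieties on which it is not big.

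\emph{Witaszek's theorem} \cite[Theorem 1.2]{Wi}. A line bundle on a projective $\ZZ$-scheme is semiample if it is semiample on every fiber, including the generic one.

\emph{The Zariski--Fujita theorem}, in the relative form of \cite{MB}. A line bundle on a projective $\ZZ$-scheme which is ample on its base locus is semiample.

\begin{lemma}\label{lift}
Let $\psi\colon V\to V'$ be a $\mathbb G_m$-equivariant morphism of affine $\Bbbk$-schemes of finite type, quasi-finite at a fixed point $z$. If $\eta$ is near $z$ and $\psi(\eta)$ has a limit under $\mathbb G_m$, then $\eta$ has a limit, and the limit is near $z$.
\end{lemma}
\begin{proof}
The integral closure $A$ of $\Bbbk[V']$ in $\Bbbk[V]$ is graded. Its elements of negative degree vanish at $\eta$, because those of $\Bbbk[V']$ do. By Zariski's Main Theorem $A_\phi=\Bbbk[V]_\phi$ for some homogeneous $\phi\in A$ with $\phi(z)\ne0$. Such a $\phi$ has degree $0$, and $\phi(\eta)\neq0$. So every function of negative degree vanishes at $\eta$, and the limit exists. It is near $z$ because functions of degree $0$ take the same values there as at $\eta$.
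\end{proof}

\subsection{Quartics and double covers of quadrics}
A \emph{presentation} is a point $(e,q,g,f)$ of $\aff=S^0\oplus S^2\oplus S^2\oplus S^4$. It defines
\begin{equation}\label{pres}
X=\{q=ey,\ y^2+gy=f\}\subset\PP(1,1,1,1,2),\qquad F=q^2+egq-e^2f .
\end{equation}
If $e\neq0$, then $X$ is the quartic $F=0$. A presentation over $\Bbbk$ is \emph{admissible} if either $e\ne0$ and $F$ is not a square, or $e=0$, $q$ is irreducible and $X$ is reduced.

A presentation \emph{has weights} $w=(w_0,\dots,w_3;\alpha,\gamma)$ if two conditions hold. First, when $x_i$ is given weight $w_i$, the monomials of $q,g,f$ have weights at least $\alpha,\gamma,2\gamma$ respectively. Second, $e=0$ if $\gamma<\alpha$. The substitution $x_i\mapsto\tau^{w_i}x_i$, $y\mapsto\tau^\gamma y$ then has a limit, obtained by keeping the terms of weight $\alpha$ and $2\gamma$ in the two equations. We put
\[
h(w)=\gamma-\alpha,\qquad \mu_a(w)=(1+a)\alpha+(1-a)\gamma-\textstyle\sum w_i=\mu_0(w)-a\,h(w).
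\]

Let $\PP$ be the projective space of quartic forms, so that $\gM=\PP\gquot G$. Let $\bD\subset\PP$ be the locus of squares, and let $\PP^\circ\supset\PP^{ss}$ be the complement of the squares of reducible quadrics.

\begin{proposition}\label{P}
\begin{enumerate}
\item The symbolic Rees algebra $\bigoplus\cI_{\bD}^{(m)}$ is finitely generated on $\PP^\circ$. Its $\Proj$ is a normal scheme $P$ with irreducible fibers over $\ZZ$. The exceptional locus is a prime $\QQ$-Cartier divisor $E$.
\item Admissible presentations form an open set $\aff^\circ\subset\aff$. The map $F$ lifts to a surjection $\aff^\circ\to P$, which pulls $E$ back to $e^2=0$. Geometric points of $P$ correspond to admissible surfaces, up to isomorphism over $\PP^3$. A point near $X$ has a presentation near one of $X$.
\item Suppose that a diagonal 1-PS $\rho$ contracts $X\in P(\Bbbk)$ to $Y\in P(\Bbbk)$. Then $X$ has a presentation with weights extending those of $\rho$, whose limit presents $Y$. It can be chosen homogeneous for any diagonal 1-PS fixing $X$.
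\end{enumerate}
\end{proposition}
\begin{proof}
Off $\bD$ take $e=1$ and $q=g=0$. Now work at $q_0^2$, where $q_0\in S^2_\Bbbk$ is irreducible. If the characteristic is not $2$, then $\bD$ is smooth, $P$ is the usual blow-up, and what follows holds with $g=0$ and an \'etale chart. So assume that the characteristic is $2$.

Choose a complement $M$ of $\Bbbk q_0$ in $S^2$, and a complement $N$ of $q_0S^2+\{\text{squares}\}$ in $S^4$. They have dimensions $9$ and $16$. Lift $q_0$, $M$ and $N$ to the Witt vectors. Over an algebraically closed valued field, if $q$ reduces to $q_0$, then
\begin{equation}\label{dagger}
r\in M,\quad f\in N,\quad f+r^2\in qS^2\quad\Longrightarrow\quad r=f=0 .
\end{equation}
To see this, scale $(r,f)$ to be integral with nonzero reduction. Reducing gives $\bar f=0$, and then $q_0\mid\bar r$, so $\bar r=0$.

Consider the chart $(q,g,f)\mapsto q^2+gq-f$ from $(q_0+M)\times M\times N$ to $\PP$. Both sides have relative dimension $34$. If $q^2+gq-f$ is proportional to $(q+r)^2$ with $r\in M$, then \eqref{dagger} gives $r=f=0$, and hence $g=0$. So near $(q_0,0,0)$ the preimage of $\bD$ is $\{g=f=0\}$, and the chart is finite after henselization.

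Give $g,f$ weights $1,2$. In characteristic zero the normal coordinates to $\bD$ have leading terms $f+g^2/4$ modulo $qS^2$. By \eqref{dagger} these have no common zero except $g=f=0$. Thus half the weight is the unique extension to the chart of the order of vanishing along $\bD$. Taking characteristic polynomials, we see that the weighted Rees algebra is integral over the symbolic one. The Artin--Tate lemma gives (1), and shows that the weighted blow-up of the chart is finite over $P$. The points of this blow-up are the presentations with $q\in q_0+M$ and $0\ne(g,f)\in M\times N$, up to scaling $y$. They are admissible by \eqref{dagger}.

Conversely, an admissible presentation $(0,q_0,g,f)$ is put in this form by a substitution $y\mapsto y+r$ and by adding a multiple of the first equation to the second. The only nonlinear step is to solve $r^2+gr\equiv f$ modulo $N+q_0S^2$. These are nine equations in $r\in M$, with a finite nonempty set of solutions. So the reduction can be done in families after a flat quasi-finite base change. This gives the open set $\aff^\circ$ and the morphism to $P$.

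Suppose that two points of the weighted blow-up have the same image in $P$. By going-down they are reductions of one smooth quartic $F$ over a valuation ring. Both models have reduced special fiber, so both are the normalization of $\{F=0\}$. This proves (2). For (3), choose $M$ and $N$ invariant under the subgroups in question, and apply Lemma \ref{lift} to the weighted blow-up.
\end{proof}

We identify points of $P$ with surfaces. Put
\[
D_a=L-\tfrac{1-a}2E,\qquad \gM(a)=\Proj R(P,D_a)^G ,
\]
and let $U(a)\subset P$ be the set where some invariant of positive degree does not vanish. An invariant section of $mD_a$ is a polynomial on $\aff$ of the form $I(F)/e^{m(1-a)}$, with $I$ an invariant of degree $m$. Under the substitution attached to weights $w$ it is multiplied by $\tau^{-m\mu_a(w)}$. Therefore:
\begin{equation}\label{HM}
\begin{gathered}
\text{if }\mu_a(w)>0,\text{ then }X\notin U(a);\\
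\text{if }\mu_a(w)=0,\text{ the invariants take the same values at $X$ and at the limit.}
\end{gathered}
\end{equation}
In the situation of Proposition \ref{P}(3) we write $\mu_a(\rho)$ and $h(\rho)$. Up to a fixed sign, these are the weights of $D_a$ and $-E/2$ at the limit.

\section{The base locus of modular forms}\label{s:base}
In this section $\Bbbk$ has characteristic $p>0$.

\subsection{Singular points and heights}
Call a point of a surface \emph{mild} in the following cases:
\begin{itemize}
\item it is smooth;
\item it is a hypersurface double point whose quadratic part is not a square;
\item it is a hypersurface double point with quadratic part $y^2$, whose cubic part modulo $y$ is not a cube (zero counts as a cube).
\end{itemize}
Mildness is open in families, and isolated mild singularities are rational double points. If a hypersurface double point is neither mild nor rational, then in suitable coordinates $(v,x,y)$ its leading form is one of the following \cite[\S24]{Li}.
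\begin{itemize}
\item \emph{Type 7}: $y^2+g_2(v,x)y-f_4(v,x)$, for the weights $(1,1,2)$.
\item \emph{Type 8}: a Weierstrass equation $y^2-x^3+\cdots$, for the weights $(1,2,3)$.
\end{itemize}
The leading form defines a curve $C$ of arithmetic genus one. At a triple point we let $C$ be the tangent cubic. The point is \emph{additive} if $C$ is singular and has no node. For an additive point of type 7 we may take $g_2=cx^2$ and $x^3\mid f_4$. For one of type 8 we may take the leading form to be $y^2-x^3$.

\begin{lemma}\label{codim}
The surfaces which are not normal, or have a non-mild point, have codimension at least $3$ in $\aff^\circ_\Bbbk$.
\end{lemma}
\begin{proof}
At a smooth point of the threefold $\{q=ey\}$, the second equation has an arbitrary $2$-jet up to scale. A singular point with degenerate quadratic part imposes $5$ conditions, and one with square quadratic part imposes $7$. The point moves in dimension $3$, and a non-normal surface has a curve of degenerate singular points. So the codimension is at least $3$. A non-mild point over the vertex of a cone also imposes three conditions: $e=0$, $q$ is singular, and the two points over the vertex coincide.
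\end{proof}

Every admissible surface has $H^1(\cO)=0$ and trivial dualizing sheaf. It has a one-dimensional formal Brauer group, with Cartier module $H^2(W\cO)$ \cite{AM}. Its height is upper semicontinuous in families.

\begin{lemma}\label{height}
An admissible surface $X$ has height at most $2$ in each of the following cases.
\begin{enumerate}
\item $X$ has a triple point, or a point of type 7 or 8, which is not additive.
\item $X$ is not normal, and all its non-isolated singular points are mild.
\end{enumerate}
\end{lemma}
\begin{proof}
If the global $2$-form is locally the residue of $dv\,dx\,dy/\Phi$, then the Hasse invariant of $X$ is the coefficient of $(vxy)^{p-1}$ in $\Phi^{p-1}$. This is the local formula for the Cartier operator, as in Fedder's criterion \cite{Fe}. In case (1) the coefficient depends only on the leading form, and it is the Hasse invariant of $C$. If $C$ has a node, the same formula at the node shows that it is nonzero. Then $X$ has height $1$.

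If $C$ is smooth, let $\pi\colon\wt X\to X$ be the weighted blow-up of the point. It resolves a simple elliptic singularity, with exceptional curve $C$.

In case (2), let $\pi\colon\wt X\to X$ be the normalization and $C\subset\wt X$ the conductor. Formally at a non-isolated singular point, $X$ is a double cover of a smooth surface. Its equation can be written $y^2+\phi by+\phi^2c$ with $\phi(0)=c(0)=0$, where $s^2+bs+c$ defines the normalization. Mildness means that $\phi$ is a coordinate, and that either $b(0)\ne0$ or $\phi,c$ are coordinates. So $C=\{\phi=0\}$ is smooth, and $\wt X$ is smooth along it.

In both situations $\omega_{\wt X}=\cO(-C)$. Hence $C$ is a disjoint union of elliptic curves, and $H^2(\wt X,\cO)=0$. Moreover $R\pi_*\cO(-C)$ is an ideal sheaf $\cI$ whose cosupport has dimension at most $1$. We obtain surjections of Cartier modules
\[
H^1(C,W\cO)\twoheadrightarrow H^2(\wt X,W\cI_C)=H^2(X,W\cI)\twoheadrightarrow H^2(X,W\cO).
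\]
So the formal Brauer group receives a nonzero map from the formal group of an elliptic curve, and its height is at most $2$.
\end{proof}

\subsection{Modular forms on $P$}

\begin{proposition}\label{B}
The sections of $m\lambda$ on $\cF^*$ pull back to invariant sections of $mD_0$. Let $\bB\subset P$ be their common zero locus, for all $m>0$. A surface in $\bB(\Bbbk)$ is not a $K3$ surface, and it has height at least $3$.
\end{proposition}
\begin{proof}
A family of $K3$ surfaces has a simultaneous resolution after a finite base change, locally on the base \cite{Ar}. By (F2) and normality, the period map is therefore regular on the $K3$ locus of $P$, except possibly at finitely many superspecial orbits. This locus is big by Lemma \ref{codim}. By (F4) the pull-back of $\lambda$ is $D_0$ over $\QQ$. The same holds over $\ZZ$, since the fibers of $P$ are irreducible. This gives the first assertion.

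Suppose that one of the superspecial orbits lies in $\bB$. Blowing up the base ideal produces a divisor over it. This divisor has dimension $34$, and the orbit has dimension at most $15$, so the divisor dominates $\cF^*_{\FF_p}$. Now $\gp$ is an isomorphism at the generic point of $\cF^*_{\FF_p}$. Hence some smooth quartic has both a superspecial reduction and a generic one. This contradicts the theorem of Matsusaka and Mumford \cite{MM}.

Let $X$ have height $n\le2$. Let $\Xi$ be the normalization of a component through $X$ of the locus of height at least $n$ in $\aff^\circ_\Bbbk$. That component has codimension at most $1$, so $K3$ surfaces form a big open subset of $\Xi$, and $\theta_n$ extends to $\Xi$. Its zero divisor is the closure of a set of surfaces of height greater than $n$. So $\theta_n$ does not vanish over $X$.

On the other hand, the boundary of $\cF^*_\Bbbk$ has dimension at most $1$. Thus $\theta_n$ extends to the normalization of the closure in $\cF^*$ of its domain of definition. It therefore satisfies a monic homogeneous equation whose coefficients are modular forms of positive weight. The equation holds on $\Xi$, so one of these coefficients does not vanish at $X$.
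\end{proof}

\subsection{Normal forms}
Let $\cW\cong\aff^{10}$ be the parameter space of \eqref{family}, and $X_t$ the surface given by $t\in\cW$. Let $\Sigma_k\subset\cW$ be the subspace where the parameters of index greater than $k$ vanish. Let $o$ be the point $x_1=x_2=x_3=y=0$.

For $t\in\Sigma_3$, let $X_t^0$ be obtained from $X_t$ by deleting the term $x_0x_3^3$. It is fixed by
\[
\rho_0=(-1,0,1,0;0,0),
\]
and it is the limit of $X_t$ under $\rho_0^{-1}$. By \eqref{HM}, all invariants agree at $X_t$ and $X_t^0$. Finally, consider the $\ZZ$-point of $P$
\begin{equation}\label{ups}
\upsilon:\qquad x_0x_2+3x_1x_3=2y,\qquad y^2=x_0x_3^3+3x_1^2x_3^2-x_1^3x_2 .
\end{equation}
Its quartic $F$ is the discriminant of the binary cubic. It lies on $E$ exactly in characteristic $2$.

\begin{theorem}\label{class}
Let $0<a<1$, and let $X$ be a $\Bbbk$-point of $\bB\cap U(a)$. Then $X$ has a point of type 7 or 8. Every such point is additive, and it can be moved to $o$ so that one of the following holds.
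\begin{enumerate}
\item[(7)] The limit of $X$ under $\rho_0$ is $X_t^0$, for some $t\in\Sigma_3$.
\item[(8A)] $X=X_t$ for some $t\in\cW$.
\item[(8B)] $X$ has weights $(0,1,3,2;3,3)$, with limit $\upsilon$.
\end{enumerate}
The reduction to the form (8A) does not use the hypothesis $X\in U(a)$.
\end{theorem}
\begin{proof}
A quartic with an additive triple point, or with a quadruple point, is GIT unstable. Consider a point over the vertex $[0,0,0,1]$ of a cone, and translate $y$ so that it vanishes there. If the second equation has no linear part, then $X$ has weights $(1,1,1,0;2,1)$, for which $\mu_a=a>0$. Otherwise we eliminate a variable. Either the quadratic part is not a square, or we may assume that $q=x_0x_2+x_1^2$ and $x_0=y^2+\cdots$. In the last case the cubic part modulo $x_1$ is $x_2(y^2+\cdots)$, which is not a cube. So the point is mild. Proposition \ref{B} and Lemma \ref{height} now show that $X$ has a point of type 7 or 8, and that every such point is additive.

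Move it to $o$. We can choose a presentation with the following properties:
\begin{itemize}
\item $q=x_0x_2+r(x_1,x_3)$;
\item no monomial of the second equation is divisible by $x_0x_2$;
\item the quadratic part at $o$ is $y^2$.
\end{itemize}
For a quartic with tangent cone $x_2^2$, take $y=x_0x_2$. For $e=0$, translate $y$ and reduce modulo $q$. In the chart $x_0=1$ we have coordinates $(v,x,y)=(x_1,x_3,y)$, and $x_2=ey-r$.

\emph{Type 7.} Give $x_0,\dots,x_3,y$ the weights $0,1,2,1,2$. Monomials of the second equation involving $x_2$ have weight at least $5$. So the $\rho_0$-limit exists, and its second equation is that of $C$. We may take it to be $y^2+cx_3^2y=x_3^3\ell(x_1,x_3)$. If $x_1^2$ does not occur in $r$, the limit has weights $(0,-1,0,1;0,1)$, for which $\mu_a>0$. So $x_1^2$ occurs. Substitutions $x_1\mapsto x_1+c'x_3$ and $y\mapsto y+c''x_3^2$ then give $X_t^0$.

\emph{Type 8.} A linear change of $x_1,x_3$ and a substitution $y\mapsto y+cx_1^2$ give a local equation of order $6$ for the weights $(1,2,3)$. There are two cases.

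\emph{Case A: $x_1^2$ occurs in $r$.} Scale so that its coefficient is $1$, and use the weights $0,1,2,2,3$. The monomials of weight at most $6$ which involve $x_2$ but not $x_0$ are
\[
x_1^3x_2,\quad x_1^2x_2^2,\quad x_1^2x_2x_3,\quad x_1x_2y .
\]
Up to sign their leading terms are $v^5,v^6,v^4x,v^3y$, and these arise from no other monomial. So the second equation has weight $6$, and its leading form is read off from $C$. The Weierstrass coordinate changes are induced by $x_3\mapsto x_3+cx_2$ and $y\mapsto y+c'x_1x_3+c''x_1x_2$. After making them and restoring the form of the presentation, we have
\[
x_0x_2+x_1^2+\kappa x_1x_3+\kappa'x_3^2=ey,\qquad y^2+g_2y=x_0x_3^3+x_1f_3+f_4 ,
\]
where $g_2,f_3,f_4$ are forms in $x_2,x_3$.

Now substitute $x_1\mapsto x_1+c_1x_3+c_3x_2$ and $y\mapsto y+c_2x_3^2+c_4x_2x_3+c_6x_2^2$, and change $x_0$ to restore the first equation. We want to kill $\kappa'$ and the coefficients of $x_3^4,x_2x_3^3,x_2^2x_3^2,x_2^4$. These are five quadratic equations in the $c_i$, with top-degree parts
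\[
c_1^2,\qquad c_2^2+2c_1c_3,\qquad c_3^2+2c_2c_4,\qquad c_4^2+2c_2c_6,\qquad c_6^2 .
\]
These have no common nonzero root, so the system has a solution. This gives \eqref{family}.

\emph{Case B: $x_1^2$ does not occur in $r$.} For the weights $0,1,3,2,3$, monomials of the second equation involving $x_2$ have weight at least $6$. So $X$ has the weights in (8B). For them $\mu_a=0$, and the limit is
\[
x_0x_2+\kappa x_1x_3=ey,\qquad y^2+a_1x_1x_3y=x_0x_3^3+a_2x_1^2x_3^2+\delta x_1^3x_2 .
\]
If $e=\kappa=0$, the weights $(1,0,1,0;2,0)$ destabilize. If $\delta=0$, we may take $a_1=a_2=0$ because $C$ is cuspidal, and $(2,0,-2,0;0,1)$ destabilizes. Otherwise the origin is a smooth point of the cuspidal cubic
\[
C:\quad y^2+a_1xy=x^3+a_2x^2+\delta(ey-\kappa x),
\]
and the pointed curve determines the limit up to coordinates. The smooth affine points of a cuspidal cubic form a single orbit under scaling. So we may take $C$ to be $(y+1)^2=(x+1)^3$, which gives \eqref{ups}.
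\end{proof}

\begin{remark}\label{flags}
A point of kind (7) determines the flag $\langle x_2\rangle\subset\langle x_2,x_3\rangle\subset\langle x_1,x_2,x_3\rangle$ of linear forms. A point of kind (8A) determines the flag $\langle x_3\rangle\subset\langle x_2,x_3\rangle\subset\langle x_1,x_2,x_3\rangle$. We call these the \emph{standard} flags.

In each case the flag is given by the weight filtration of the local ring, refined by vanishing at the singular point of $C$. So it is intrinsic. It is computed from the local equation by extracting roots of perfect squares and cubes, and by locating that singular point. Suppose therefore that such a point specializes to one of the same kind, at which $C$ has a single singular point. Then its flag specializes to the flag of the limit.
\end{remark}

\section{The Type IV strata over $\ZZ$}\label{s:strata}

\subsection{The toric model}
Give $t_j$ the bidegree $(j,1)$, and $t_5'$ the bidegree $(10,2)$. The substitution with weights
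\[
\rho_k=(0,\ k-3,\ 2k-6,\ 2k-4;\ 2k-6,\ 3k-6)
\]
preserves the family \eqref{family}. It multiplies $t_j$ by $\tau^{k-j}$ and $t_5'$ by $\tau^{2k-10}$, and $\mu_a(\rho_k)=1-ak$. So an invariant section of $mD_a$ restricts to a polynomial of bidegree $(m,ma)$ on $\cW$. In particular, modular forms of positive weight vanish on $\cW$.

Let $W(a)$ be the $\Proj$ of the ring of polynomials of these bidegrees. It is a projective toric scheme over $\ZZ$. It is the quotient of the open set $\cW(a)$ of points having a nonzero parameter of index at most $1/a$ and a nonzero parameter of index at least $1/a$. The walls of this toric problem are the positive numbers in \eqref{crit}, and $\cW(a)$ is empty for $a<1/9$. For $k\ge2$, the exceptional locus of $W(\frac1k+\epsilon)\to W(\frac1k)$ is the image of $\Sigma_k$. On each fiber it is contracted to a point if $k\ne5$. If $k=5$ it is mapped to $\PP^1$ by $[t_5^2:t_5']$.

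\subsection{The critical surfaces}
For $k\geq4$, a \emph{critical surface of index $k$} is a surface $X_t$, $t\neq0$, all of whose nonzero parameters have index $k$. The critical surfaces of index $2$ and $3$ are the double covers
\[
y^2+x_3^2y=0\qquad\text{and}\qquad y^2=x_1x_3^3
\]
of the cone $x_0x_2+x_1^2=0$. Critical surfaces of index $k\neq5$ are unique up to $T$. Those of index $5$ are classified up to $T$ by $[t_5^2:t_5']$.

Let $k\ge2$ be the largest index occurring in $t$. Then $\rho_k$ contracts $X_t$, or $X_t^0$ if $k\le3$, to a $T$-translate of a critical surface of index $k$. In particular $X_t$ is admissible.

A \emph{line} or \emph{plane} in a surface is a subvariety mapping isomorphically onto a line or plane of $\PP^3$. Call a surface \emph{special} if it contains a plane, a line of singular points, or a line through a non-mild point. This is a closed condition.

\begin{lemma}\label{unique}
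If $t\notin\Sigma_3$, then $o$ is the only non-mild point of $X_t$, and $X_t$ is not special.
\end{lemma}
\begin{proof}
In the charts $x_0=1$ and $x_2=1$, a critical surface of index $k\geq4$ has equations
\begin{align*}
y^2+(t_6v^4-t_4v^2x)y&=x^3-t_5v^3x^2-t_5'v^6x+t_7v^5x-t_9v^7,\\
y^2+(t_4x+t_6)y&=-v^2x^3+v(t_5x^2+t_7x+t_9)+t_5'x ,
\end{align*}
where only the parameters of index $k$ are nonzero. Apart from $o$, the singularities in these charts are a node if $k=7$, and at most one curve of normal crossing or pinch points if $k=4,5$. The point over the vertex is mild, by the first paragraph of the proof of Theorem \ref{class}. No singular curve lies over a ruling. Over the ruling through $o$ lies the irreducible curve $y^2=x^3$. This proves the lemma for critical surfaces.

In general, contract $X_t$ to a critical surface by $\rho_k$. The weights of $\rho_k$ are strictly increasing, so a point other than $o$ tends to a point other than $o$. Both assertions follow by openness.
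\end{proof}

Let $Y$ be a critical surface of index $k$. Its stabilizer preserves the cone. If $k\ge4$, it also preserves the flag at $o$, and the linear form $x_0$, which vanishes to order two at the point over the vertex. So its reduced identity component is the image $H\subset T$ of $\rho_k$. If $k=3$, it preserves $x_1$ for the same reason, and it preserves the plane $x_3=0$ of the singular conic. So the reduced identity component is the two-dimensional torus $H$ of weights $(-n,0,n,m)$. If $k=2$, it is $\SO_3\times\mathbb G_m$, with this same $H$ as maximal torus.

\begin{lemma}\label{attract}
Suppose that a 1-PS with $h>0$ contracts $X$ to a critical surface $Y$ of index $k$.
\begin{enumerate}
\item If $k\le3$, then $X$ has a point of type 7.
\item If $k\ge4$, then $X$ is $G$-conjugate to some $X_t$ with $t\notin\Sigma_3$. For every such $t$ we have $t\in\Sigma_k$, and the $\rho_k$-limit of $X_t$ lies in $TY$.
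\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{P}(3), the local equation of $X$ at $o$ is that of $Y$ plus terms of greater weight.

(1) We may assume that the weights are $(-n,0,n,m)$, with $n\geq0$ and $m>0$. Then $v,x,y$ have weights $n$, $m+n$, $\gamma+2n$, where $\gamma\ge3m/2$. No monomial $v^ix^jy^l$ with $i+j+2l\le3$ has weight greater than that of $y^2$. So $o$ has type 7.

(2) The 1-PS is a multiple of $\rho_k$. For it, $x$ has more than twice the weight of $v$. So $o$ is a point of kind (8A) with the standard flag, and $X=uX_t$ for some $u\in G$ preserving that flag. By Lemma \ref{unique}, the same is true of $u$ whenever $X=uX_t$ with $t\notin\Sigma_3$. The element $\rho_k(\tau)u\rho_k(\tau)^{-1}$ has a limit in $T$, so the $\rho_k$-limit of $X_t$ lies in $TY$. If a parameter of index greater than $k$ were nonzero, this limit would be a reduced double cover of the cone without the term $x_0x_3^3$. Hence $t\in\Sigma_k$, and a parameter of index $k$ is nonzero.
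\end{proof}

\subsection{Stability}

\begin{lemma}\label{special}
Suppose that $X$ has weights with $\alpha,\gamma\ge\frac12\sum w_i$, where the $w_i$ are not all equal. Then $X$ is special.
\end{lemma}
\begin{proof}
Normalize so that $\sum w_i=0$ and $w_0\le\dots\le w_3$. For every value of $e$, all monomials of $F$ have nonnegative weight. Since being special is closed, we may assume that $e\ne0$.

We are done if $F\in(x_3)$, if $F\in(x_2,x_3)^2$, or if $F$ has multiplicity at least $3$ at $[1,0,0,0]$. Otherwise
\[
w_2\ge0,\qquad 3w_1+w_3\ge0,\qquad w_0+w_3\ge0 .
\]
These inequalities imply $w_1+w_2\le0$, $w_0<w_1$ and $w_2<w_3$. So the quadratic part at $[1,0,0,0]$ is $x_3^2$, and
\[
F|_{x_3=0}=cx_0x_2^3+f_4(x_1,x_2).
\]
The point is not mild. If $x_1^4$ occurs, then $w_1=w_2=0$, and so $c=0$. In either case a line passes through the point.
\end{proof}

\begin{lemma}\label{sigma3}
Let $t\in\Sigma_3$ have largest index $k\in\{2,3\}$.
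\begin{enumerate}
\item If $t_0\neq0$, the quartic $X_t^0$ is GIT semistable.
\item Suppose that a 1-PS $\rho$ commutes with $\rho_0$, that $X_t^0$ has a $\rho$-limit in $P$, and that $h(\rho)>0$. Then $\mu_{1/k}(\rho)\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curve $C=\{y^2+t_2x_3^2y=t_3x_1x_3^3\}$ has exactly one singular point. There the function $x_0x_2=t_0y-x_1^2-t_1x_1x_3$ does not vanish.

Take any basis of $\langle x_1,x_3\rangle$, denoted again by $x_1,x_3$, with weights $w_1\le w_3$. Take any presentation with $q=x_0x_2+r$ and with $r,g,f$ forms in $x_1,x_3$. Suppose that
\begin{equation}\label{destab}
\text{$g$ has weight greater than $w_1+w_3$, and $f$ has weight greater than $2(w_1+w_3)$.}
\end{equation}
Then $x_3^2\mid g$ and $x_3^3\mid f$. So the singular point of $C$ is $x_3=y=0$, and therefore $x_1^2$ occurs in $r$.

(1) Otherwise Kempf's theorem gives a destabilizing 1-PS commuting with $\rho_0$, with $\sum w_i=0$. Use the presentation with $y=x_0x_2$, so that $r=0$. The monomial $x_0^2x_2^2$ shows that $w_1+w_3<0$. Hence \eqref{destab} holds, a contradiction.

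(2) The limit lies over an irreducible quadric, so $\alpha=w_0+w_2$. By Proposition \ref{P}(3), and after reducing modulo the first equation, we have a presentation as above with the weights of $\rho$. If $\mu_{1/k}>0$, then $\mu_0>0$, that is $\gamma>w_1+w_3$. So \eqref{destab} holds, and $\alpha\le2w_1$. As $C$ is reduced, $\gamma\le2w_3$. This gives $\mu_{1/2}\le0$. If $k=3$, the singular point is a cusp, so $x_1x_3^3$ occurs in $f$ and $2\gamma\le w_1+3w_3$. This gives $\mu_{1/3}\le0$.
\end{proof}

\section{The flips}\label{s:flips}

A big affine open subset of a separated noetherian scheme is the whole scheme. We use the following consequence. Let $U\subset P$ be a big invariant open set with an affine quotient map onto a projective scheme, to which $D_a$ descends as an ample class. Then $U=U(a)$, the ring $R(P,D_a)^G$ is finitely generated, and the quotient is $\gM(a)$.

We prove the following statement by descending induction, for $a$ slightly smaller than each positive number in \eqref{crit}.

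\begin{itemize}
\item[$(*_a)$] The set $U(a)$ is as above, and both $L$ and $E$ descend to $\QQ$-Cartier classes on $\gM(a)$. The set $U(a)$ contains $\upsilon$, and it contains $X_t$ for all $t\in\cW(a)$. The image $W$ of $W(a)$ in $\gM(a)$ is disjoint from $\upsilon$.
\end{itemize}

Here are three consequences. The map $W(a)\to W$ is finite, because $D_a$ is ample on both sides. By Theorem \ref{class}, the base locus of modular forms on $\gM(a)$ is $W\cup\upsilon$; it suffices to check this at closed points. Finally,
\begin{equation}\label{stable}
\text{every non-special surface in $U(a)$ is stable.}
\end{equation}
Indeed, at a point which is not stable some nontrivial 1-PS has a limit in $U(a)$. Both $L$ and $E$ have weight zero there, so $\alpha=\gamma=\frac12\sum w_i$, and Lemma \ref{special} applies. Note that \eqref{stable} uses only the first sentence of $(*_a)$.

\subsection{The critical value $1$}

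\begin{proposition}\label{start}
The statement $(*_{1-\epsilon})$ holds.
\end{proposition}
\begin{proof}
Apply relative GIT to $P$ over $\PP^{ss}$, with the polarization $-E$. A point over $\PP^{ss}$ is unstable exactly when some 1-PS has a limit over $\PP^{ss}$ with $\mu_1=0$ and $h>0$. The square of a smooth quadric is semistable. So by Lemma \ref{special}, every unstable point of $P$ is special or is a double cover of a cone. The semistable locus is therefore big, and it is $U(1-\epsilon)$.

Let $t\in\cW(1-\epsilon)$, so that $(t_0,t_1)\ne(0,0)$. If $t\notin\Sigma_3$, then $X_t$ is semistable by Lemma \ref{unique}. If $t\in\Sigma_3$, then $X_t^0$ is semistable by Kempf's theorem and Lemma \ref{sigma3}, and hence so is $X_t$.

The surface $\upsilon$ is fixed by a 1-PS whose centralizer is $T$. By Kempf's theorem, it is enough to test on $T$ that it is semistable with closed orbit. If the characteristic is not $2$, then $F$ contains $x_0^2x_2^2$, $x_0x_3^3$ and $x_1^3x_2$. The product of these monomials is $(x_0x_1x_2x_3)^3$, so $F$ has a closed orbit; also $F$ is not a square. In characteristic $2$, a 1-PS of $T$ with semistable limit must fix $x_0x_2+x_1x_3$. It then gives opposite weights to $x_0x_3^3$ and $x_1^3x_2$. So it either fixes $\upsilon$ or has $h<0$.

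If $\upsilon$ and $X_t$ had the same image, $\upsilon$ would therefore lie in the closure of the orbit of $X_t$. For $t\notin\Sigma_3$ this contradicts \eqref{stable}. For $t\in\Sigma_3$ the surface $X_t$ is singular along a conic. The singular locus of $\upsilon$ is a twisted cubic, which contains no limit of conics.
\end{proof}

\subsection{The contraction}
Assume $(*_{a'})$, and let $1/k$ be the next smaller number in \eqref{crit}. Write $U^+=U(a')$ and $\gM^+=\gM(a')$.

\begin{proposition}\label{contract}
The class $D_{1/k}$ is semiample on $\gM^+$. The exceptional locus of the resulting morphism $\varphi\colon\gM^+\to\gM^0=\gM(1/k)$ is the image of $\Sigma_k$.
\end{proposition}
\begin{proof}
The class $D_{1/k}$ is a positive combination of the ample class $D_{a'}$ and of $D_0$. So it is big on every subvariety of a fiber that is not contained in $W\cup\upsilon$. On $W(a')$ it is semiample. Hence it is nef, and the union $\mathbb E$ of the subvarieties on which it is not big is the image of $\Sigma_k$.

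Work on a fiber over $\overline\FF_p$. If $k\ne5$, then $D_{1/k}$ is numerically trivial on $\mathbb E$, hence torsion. Let $k=5$. By \eqref{stable} and Lemma \ref{attract}(2), the value $[t_5^2:t_5']$ depends only on the image of $t$ in $\mathbb E$. So it defines a morphism to $\PP^1$ on a scheme which is finite and universally homeomorphic over $\mathbb E$. There $D_{1/5}$ is numerically equivalent to a positive multiple of $\cO(1)$, hence $\QQ$-linearly equivalent to it. By \cite[Lemma 1.4]{Kee} it is semiample on $\mathbb E$. In all cases Keel's theorem gives semiampleness on the fiber.

On the generic fiber, $D_{1/k}$ is nef and big. Its ring of sections is $R(1/k,1)\otimes\QQ$ by (F4), and this is finitely generated by \cite[Theorem 1.2]{ADL}. So it is semiample \cite[Theorem 2.3.15]{Laz}. We conclude by Witaszek's theorem.
\end{proof}

In particular $U(a)=U^+$ and $\gM(a)=\gM^+$ for $1/k<a\le a'$. We call $\varphi(\mathbb E)$ the \emph{center}. Its geometric points are the images of the critical surfaces of index $k$.

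\subsection{The quotient at a critical value}
The class $D_{1/k}$ need not be ample on $P$, so the next result does not follow from GIT.

\begin{proposition}\label{affine}
The morphism $\pi\colon U^0=U(1/k)\to\gM^0$ is affine. Critical surfaces of index $k$ over $\overline\FF_p$ have closed orbits in $U^0$.
\end{proposition}

Consider an affine open subset of $\gM^0$ which misses the center. Its preimage in $U^+$ is a big affine open subset of its preimage in $U^0$, so the two are equal. It remains to work near the image $c$ of a critical surface $Y$ over $\Bbbk=\overline\FF_p$.

\begin{proof}[Proof for $k=2$]
The discriminant of the restriction of $F$ to a variable line is divisible by $e^4$. The quotient $\Psi$ is a form of degree $12$ in the Pl\"ucker coordinates, and its coefficients are sections of $6D_{1/3}$. Taking $F=q(q+ex_3^2)$ we find, up to signs,
\[
\Psi(Y)=(p_{02}^2+4p_{01}p_{12})^2\,(p_{03}p_{23}+p_{13}^2)^4 .
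\]
The coefficients of $F^2\otimes\Psi$ are sections of $8D_{1/2}$. This covariant has total degree $32$ in the $x_i$. At $Y$ it has a term of degree $0$ in $x_1$, and a term of degree at least $16$ in $x_1$. So $T/H$ acts on it with weights of both signs.

The class $D_{1/2}$ is a positive combination of $D_{1/3}$ and an ample class. Hence, for suitable $m$, some finitely generated $G$-module of sections of $mD_{1/2}$ vanishes on $\{\Psi=0\}$ and embeds $P'=\{\Psi\neq0\}$. We include in it the coefficients of a power of $F^2\otimes\Psi$. The vector representing $Y$ is fixed by $H$, whose centralizer is $T$, and its $T$-orbit is closed. By Kempf's theorem its $G$-orbit is closed. So some invariant form $\sigma$ vanishes on $\overline{P'}\setminus P'$ and not at $Y$. The preimage in $U^0$ of the neighborhood $\{\sigma\neq0\}$ of $c$ is then the affine scheme $\overline{P'}\cap\{\sigma\neq0\}$.
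\end{proof}

Now let $k\ge3$, and work over the strict henselization of $\ZZ$ at $p$. Let $\Omega\subset U^0$ be a $T$-invariant affine neighborhood of $Y$, on which multiples of $L$ and $E$ are trivialized by semi-invariants.

\begin{claim}\label{claim}
Let $\eta\in P(K)$ be near $Y$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\eta\in U^+$ and $\pi(\eta)=c$.
\item[(b)] $\eta\notin U^+$, and a 1-PS of $H$ with $h>0$ contracts $\eta$ to $Y$.
\end{enumerate}
Then there are $u\in G(K)$ near $1$, and a possibly trivial 1-PS $\rho$ of $H$, such that $u\eta$ has a $\rho$-limit in $\Omega\cap GY$. In case (b) one can take $h(\rho)=0$.
\end{claim}
\begin{proof}
Let $k\ge4$. In case (b), Lemma \ref{attract} gives $\eta\in GX_t$ with $t\in\Sigma_k$. Since $\eta\notin U^+$, the parameters of index less than $k$ vanish. So $\eta\in GY$, and we take $\rho$ trivial.

In case (a), $\eta$ has the same image in $\gM^+$ as some $X_t$ with $t\in\Sigma_k$. By \eqref{stable}, $\eta\in GX_t$. The $\rho_k$-limit of $X_t$ lies in $TY$; for $k=5$ this holds because $[t_5^2:t_5']$ is constant on the connected fiber $\varphi^{-1}(c)$. The non-mild point of $\eta$ specializes to $o$, by Lemma \ref{unique}. By Remark \ref{flags}, some $u$ near $1$ makes its flag standard. Then the $\rho_k$-limit of $u\eta$ lies in $TY$.

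Let $k=3$. In both cases $\eta\in\bB$, and $\eta$ has a point of type 7. In case (b) this is \eqref{HM} and Lemma \ref{attract}. In case (a), $\eta$ lies over the image of $\Sigma_3$. Theorem \ref{class} and \eqref{stable} then leave only surfaces with a point of type 7, and conjugates of $X_t$ with $t\in\Sigma_3$. The latter have such a point at $[0,0,1,0]$.

This point specializes to one of the two points of type 7 of $Y$, given by $x_1=x_3=0$. The symmetry $x_0\leftrightarrow x_2$ fixes $Y$ and normalizes $H$, so we may assume that it specializes to $o$. Choose $u$ near $1$ making the flag standard. Apply Theorem \ref{class} with $a=1/3$. The $\rho_0$-limit of $u\eta$ is conjugate to some $X_t^0$ with $t_3\neq0$, by an element preserving the flag. So for $n\gg0$ the limit of $u\eta$ under $(-n,0,n,1)$ lies in $TY$. This proves (a), and it shows that the $\rho_0$-limit lies in $\Omega$. In case (b) we have $X_t^0\notin U^+$, so $t_0=t_1=t_2=0$. Then the $\rho_0$-limit lies in $GY$.
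\end{proof}

\begin{proof}[Proof of Proposition \ref{affine} for $k\ge3$]
\emph{Step 1: a slice.} Choose $\dim G/H$ functions on $\Omega$, semi-invariant under $H$, which restrict to local coordinates at $Y$ on the orbit $GY$. Let $S$ be an irreducible component through $Y$ of their zero locus, with its reduced structure. Then $Y$ is isolated in $S\cap GY$. Since $H$ is the reduced identity component of the stabilizer, the map
\[
\psi\colon G\times^HS\to U^0
\]
is quasi-finite at $[1,Y]$. It is dominant, by a count of dimensions.

Suppose that the point $\eta$ of Claim \ref{claim} lies in $S$. Lemma \ref{lift}, applied to $\psi$, shows that $[u,\eta]$ has a $\rho$-limit near $[1,Y]$. So $\eta$ has a $\rho$-limit in $S\cap GY$ near $Y$. That is, $\rho$ contracts $\eta$ to $Y$.

\emph{Step 2: $S\gquot H\to\gM^0$ is quasi-finite at the image $\bar Y$ of $Y$.} Let $S^+\subset S$ be the $H$-semistable locus for $D_{a'}$. It contains the nonempty set $S\cap U^+$, so the projective morphism $S^+\gquot H\to S\gquot H$ is surjective. It does not contain $Y$.

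A point of $S^+$ over $\bar Y$ is contracted to $Y$ by some 1-PS of $H$. Every such 1-PS has $h>0$, because the point is semistable and $Y$ is not. By Claim \ref{claim}(b) and Step 1, the point lies in $U^+$. After shrinking $S\gquot H$ we may therefore assume that $S^+\subset U^+$.

Suppose that a curve through $\bar Y$ is mapped to $c$. Lift a nonconstant $K$-point of it, near $\bar Y$, to a point $\eta\in S^+$. After translating by $H(K)$, we may assume that $\eta$ is near $Y$. By Claim \ref{claim}(a) and Step 1, $\eta$ maps to $\bar Y$. This is a contradiction.

\emph{Step 3: conclusion.} Replace $\gM^0$ and $S\gquot H$ by their henselizations at $c$ and $\bar Y$, and replace $U^0$ and $S$ by the corresponding base changes. Now $S\gquot H$ is finite over $\gM^0$, and $V=G\times^HS$ is affine. Let $U^s\subset U^0$ be the set of stable points of $U^+$ not lying over the center. It is saturated for $\pi$. It is big, by \eqref{stable} and Lemma \ref{codim}.

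The map $\psi$ is proper over $U^s$. To check the valuative criterion, let $\xi$ be a point of $V$ whose image is an integral point of $U^s$. Its image in $V\gquot G=S\gquot H$ is integral. So, after a field extension, some translate $u\xi$ is integral. Then $u\psi(\xi)$ is an integral point of $U^s$. Since $G$ acts properly on $U^s$, the element $u$ is integral, and hence so is $\xi$.

Thus $\psi$ is an affine morphism to a normal scheme, it is finite over a big open subset, and every component of $V$ dominates. The characteristic polynomial of a function on $V$ has regular coefficients on $U^s$, hence on $U^0$. So $\psi$ is finite and surjective. By Chevalley's theorem $U^0$ is affine. The orbit $GY$ is closed, being the image of the closed orbit $G/H\subset V$.
\end{proof}

\subsection{The flip}

\begin{proposition}\label{flip}
The statement $(*_{1/k-\epsilon})$ holds. The diagram $\gM^-=\gM(\frac1k-\epsilon)\to\gM^0\leftarrow\gM^+$ is a flip, and the exceptional locus in $\gM^-$ is flat over $\ZZ$.
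\end{proposition}
\begin{proof}
By Proposition \ref{affine} we can apply relative GIT to $U^0\to\gM^0$, with the polarization $D_0$. We obtain an open set $U^-$, with a quotient projective over $\gM^0$. Away from the center $D_0$ descends, so there $U^-=U^+$. Hence $U^-$ is big, it equals $U(\frac1k-\epsilon)$, and nothing changes near $\upsilon$.

Let $t\in\cW(\frac1k-\epsilon)$ be a closed point, so that some parameter of index greater than $k$ is nonzero. We have $X_t\in U^0$, because $W(a')\to W(1/k)$ is surjective. Suppose that $X_t\notin U^-$.

If $t\in\Sigma_3$, then $k=2$. Kempf's theorem, applied to $X_t^0$, gives a 1-PS commuting with $\rho_0$, with $\mu_{1/2}=0$ and $h>0$. This contradicts Lemma \ref{sigma3}. If $t\notin\Sigma_3$, Kempf's theorem gives a 1-PS with $h>0$ which takes $X_t$ into the closed orbit of its fiber. That is the orbit of a critical surface of index $k$. This contradicts Lemmas \ref{unique} and \ref{attract}. So $(*_{1/k-\epsilon})$ holds.

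The exceptional locus in $\gM^-$ is the image of $U^-\setminus U^+$, so it has codimension at least $2$. Let $X$ be a point of $U^-\setminus U^+$ over $\overline\FF_p$. By the numerical criterion and Proposition \ref{P}(3), it has a presentation with weights satisfying $\mu_{1/k}=0$ and $h<0$. Having given weights is a linear condition, so the presentation lifts to the Witt vectors with the same weights. The generic fiber of the lift lies in $U^-$ by openness, and it does not lie in $U^+$ by \eqref{HM}. This proves flatness.
\end{proof}

This completes the induction. For $a'$ slightly less than $1/9$ the set $W$ is empty, so $D_0$ is nef on $\gM(a')$. Hence $\gM(a)=\gM(a')$ for all $0<a<1/9$.

\section{Blow up of the section $\upsilon$, and proofs of the theorems}\label{s:ups}

The schemes $\gM(a)$, $0<a<1$, are all isomorphic near $\upsilon$. There the base ideal of a very ample system $|m\lambda|$ is supported on $\upsilon$. Let $\wt\gM(a)\to\gM(a)$ be the normalized blow-up of this part of the base ideal.

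\begin{proposition}\label{extract}
The exceptional divisor of $\wt\gM(a)\to\gM(a)$ is $H_u$, and $\wt\gM(a)$ is isomorphic to $\cF$ in codimension one.
\end{proposition}
\begin{proof}
Since $\upsilon$ is a section, the exceptional divisor maps finitely to $\cF^*$. So each of its components is a divisor of $\cF^*$. By (F1), the only vertical divisors of $\cF^*$ are the fibers, and by (F2) these already appear on $\gM(a)$. By (F4), the only horizontal divisor missing from $\gM(a)$ is $H_u$. Conversely, by the same facts, every divisor of $\gM(a)$ appears on $\cF$.
\end{proof}

So $R(a,b)$ is the ring of sections on $\wt\gM(a)$ of
\[
D(a,b)=\lambda+\tfrac a2H_h+\tfrac b2H_u=D_a-\tfrac{1-b}2H_u .
\]
This class is ample for $b$ slightly less than $1$. The classes $\lambda$ and $L$ have no base points on $H_u$, the latter because the quartic of $\upsilon$ is semistable. So the base locus of $D(a,a)=(1-a)\lambda+aL$ misses $H_u$. On that base locus $D(a,a)$ equals $D_a$, which is ample there. By the Zariski--Fujita theorem, $D(a,a)$ is semiample.

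\begin{proof}[Proof of Theorem \ref{two}]
By convexity, $D(a,b)$ is ample on $\wt\gM(a)$ for $a<b<1$. For $b=1$ the model is $\gM(a)$. Together with Section \ref{s:flips}, this proves the assertion over $\ZZ$.

Over $\ZZ[1/2]$ the section $\upsilon$ misses $H_h$. So $D(a,0)=\lambda+\frac a2H_h$ has no base points on $H_u$, and it is semiample by the same argument. Thus $D(a,b)$ is ample on $\wt\gM(a)$ for all $0<b<1$. Since $\omega$ and $\upsilon$ are now disjoint, the construction also applies to $\gM(1)=\gM$.

Suppose that over $\ZZ_{(2)}$ the rectangle lies in one chamber. Its model is then $\wt\gM(1-\epsilon)$, so $D(1,0)=L-\frac12H_u$ is nef there. This class is trivial on the generic fiber of $H_h$. Being nef, it is numerically trivial on the special fiber of $H_h$ as well.

Now $H_h$ is the pull-back of the $\QQ$-Cartier divisor $E$ on $\gM(1-\epsilon)$. By \eqref{ups}, this divisor passes through $\upsilon$ in characteristic $2$. So $H_h$ contains the whole special fiber of $H_u$. On that fiber $L$ is trivial and $-H_u$ is ample, a contradiction.
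\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\cF(0)=\cF^*$ by (F1). We have $\cF(1)=\gM$, because $\lambda+\Delta$ is the pull-back of $L$ under $\wt\gM(1-\epsilon)\to\gM$. For $0<\beta<1$, the semiampleness of $D(\beta,\beta)$ gives finite generation and a morphism $\wt\gM(\beta)\to\cF(\beta)$.

A curve contracted by this morphism meets $H_u$, so it is not contained in the base locus of $\lambda$ or of $L$. Hence it has degree zero for both classes, and it misses both base loci. (If $\beta$ is critical, apply this to the strict transform in an adjacent chamber.) These conditions do not depend on $\beta$. The exceptional loci of the flips lie in the two base loci, so the contracted curves miss them. Therefore the models $\cF(\beta)$ have the same walls and the same flips as the models $\gM(\beta)$.

Statements (1) and (3) now follow from Propositions \ref{contract} and \ref{flip}. The generic fiber of the exceptional locus on the left is the strict transform of $Z^j$, by \cite[Theorem 1.2(5)]{ADL}. The image of $\Sigma_k$ is irreducible and dominates the base, so it is flat.

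Modular forms have no base points on $\wt\gM(\epsilon)$. So $\cF(\epsilon)\to\cF^*$ is a morphism, and it is small by Proposition \ref{extract}. The class $-\Delta$ is relatively ample for $\cF(1-\epsilon)\to\gM$, so the exceptional locus is $H_h\cup H_u$. The images of these divisors are $\omega=(x_0x_2+x_1x_3)^2$ and $\upsilon$. They agree in characteristic $2$ by \eqref{ups}. They differ in every other characteristic, by the proof of Proposition \ref{start}. This proves (2).

For (4), the fibers $\cF(\beta)_\Bbbk$ and $\cF_\Bbbk$ are irreducible and birational, by Proposition \ref{extract}. The flips are small on every fiber, because their exceptional loci are flat. The morphism $\wt\gM(\epsilon)_\Bbbk\to\cF^*_\Bbbk$ contracts no divisor. Indeed it is finite on $H_u$, and a general point of any other divisor is a $K3$ surface by Lemma \ref{codim}, so (F2) applies. Hence, for $\beta<1$, the varieties $\cF(\beta)^\nu_\Bbbk$ and $\cF^\nu_\Bbbk$ are isomorphic in codimension one, and $\lambda+\beta\Delta$ is ample on the first. For $\beta=1$ use the birational morphism $\cF(1-\epsilon)_\Bbbk\to\gM_\Bbbk$. Finally, each modification is nontrivial on every fiber, by semicontinuity of fiber dimension.
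\end{proof}

\end{document}
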